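# Infinitely many sinks, fast growth of periodic points and high emergence are Kolmogorov typical in $C^\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension at least three we construct a nonempty $C^2$-open set $U$ of diffeomorphisms with the following property. For $2\le r\le\infty$, a generic finite-parameter $C^r$ family in $U$ has, at every parameter, infinitely many sinks, arbitrarily fast growth of the number of periodic points, and stretched exponential emergence. This answers Arnold's Problem 1992-13 negatively in the $C^\infty$ case. The proof reduces the dynamics, for all parameters at once, to normally attracting surfaces.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d\ge3$, and let $\Pi=[0,1]^k$. A *$C^r$ family in* an open set $U$ of diffeomorphisms is a $C^r$ map $(a,p)\mapsto f_a(p)$ on $\Pi\times M$ with every $f_a\in U$. A property is *Kolmogorov typical* (or *Arnold prevalent*) in $U$ if a Baire generic family in $U$ has it at almost every parameter.

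The *emergence* $\mathscr E_f(\epsilon)$ is the least number of probability measures $\mu_i$ such that
$$\limsup_{n\to\infty}\int_M\min_i W_1\Big(\frac1n\sum_{j<n}\delta_{f^jp},\ \mu_i\Big)\,dp<\epsilon ,$$
where $W_1$ is the Wasserstein distance.

Pugh and Shub conjectured that a typical diffeomorphism has finitely many sinks (see [6]). Arnold asked for a proof that the number of periodic points of a typical smooth map grows at most exponentially [1, Problem 1992-13]. Berger conjectured that super-polynomial emergence is typical in some open set of diffeomorphisms [6, Conjecture A].

### Previous results

* For **finite** $r$, Berger constructed special open sets **of families** in which a generic family has, at every parameter, infinitely many sinks [5, 6] or fast growth of periodic points [7]. These open sets depend on $r$ and $k$. In [7] he left the $C^\infty$ case of Arnold's problem open, and conjectured that one open set of diffeomorphisms should work for generic families with any number of parameters.
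* Berger, Crovisier and Pujals [11] obtained infinitely many sinks on an open dense set of parameters, for generic families in an open set of local diffeomorphisms of surfaces, with $2\le r<\infty$. They list Arnold prevalence and the $C^\infty$ case as open problems.
* Mints and Turaev [15] recently reached $r=\infty$. In sectionally dissipative Newhouse domains they find a dense set of families with infinitely many sinks on some open set of parameters. Their result gives neither genericity nor full measure.
* In the dissipative setting, high emergence is known to be locally Baire generic [9]. Its Kolmogorov typicality was proved for symplectomorphisms by Berger and Turaev (see the survey [8]). Asaoka [2] settled the area-preserving version of Arnold's problem.

### New results

**Theorem A.** *There is a nonempty open set $U\subset\mathrm{Diff}^2(M)$ with the following property. Let $k\ge0$ and $2\le r\le\infty$, and let $(b_n)$ be a positive sequence. For a generic $C^r$ family $(f_a)_{a\in\Pi}$ in $U$ and for **every** $a\in\Pi$:*

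1. *$f_a$ has infinitely many sinks;*
2. *$\limsup_n b_n^{-1}\,\#\{\text{hyperbolic fixed points of }f_a^n\}=\infty$;*
3. *$\limsup_{\epsilon\to0}\log\log\mathscr E_{f_a}(\epsilon)/|\log\epsilon|\ge1$.*

Thus, in every dimension $d\geq3$, the Pugh–Shub conjecture fails in $C^\infty$ and Arnold's problem has a negative answer in $C^\infty$. For $2\le r\le\infty$, the coexistence of infinitely many sinks is locally Arnold prevalent, and the two conjectures of Berger quoted above hold. Since $U$ is an open set of maps, the theorem is also new for finite $r$. We do not treat surfaces, $r=1$, or analytic families.

Theorem A follows from a reduction to dimension two. A smooth family has an *attracting periodic disc of period $N$ over $V\subset\Pi$* if there are charts $(x,u)\in B^{d-2}\times B^2$, smooth in $a\in V$, whose domains are disjoint from their first $N-1$ images, and in which
$$f_a^N(x,u)=(g_a(x,u),u),\qquad |g_a(x,u)|\le|x|/2 .$$

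**Theorem B.** *Let $2\le r<\infty$ and $N_0\ge1$. Every $C^\infty$ family in $U$ can be $C^r$-approximated by a $C^\infty$ family having attracting periodic discs of periods at least $N_0$ over finitely many closed boxes whose relative interiors cover $\Pi$. Where two boxes overlap, the orbits of the two chart domains are disjoint.*

### Method

The strategy is that of Barrientos [3]. Near cycles involving a blender [12], he finds normally attracting surfaces on which the return map is close to a Hénon map [13], and then imports a two-dimensional phenomenon. We carry out such a reduction at all parameters of an arbitrary family.

The main new step is §4. One blender and one saddle of a different index produce parablenders of any prescribed order, at every parameter, after an arbitrarily small perturbation.

Several other ideas are borrowed. Parablenders and their use through cut-offs in the parameter come from [5] (see also [4]), and their description by jets from [10]. Negative multipliers are used to cancel jets in [11]. Periodic discs and compositions of Hénon maps are central in Turaev's work [16]. The emergence estimate follows [9].

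## 2. The open set

Use coordinates $(x,y,z)\in\mathbb R^{d-2}\times\mathbb R\times\mathbb R$ and the maximum norm. We choose small constants $\delta\gg\varepsilon\gg\nu$, in this order. Constants in $O(\delta)$ depend only on $d$. Constants in $O(\nu)$ depend only on the model map $f_*$ below.

Put $\gamma=1-10^{-4}$ and
$$g_\pm(y)=\tfrac32y\mp\tfrac34,\qquad g_Q(y)=-\gamma y,\qquad g_1(y)=g_2(y)=y/2 .$$
Define nine planar maps:
$$H_i(y,\zeta)=(g_i^{-1}(y),\zeta)\quad(i=+,-,Q,1,2),\qquad H_P=(\varepsilon y/2,\ \zeta),$$
$$H_3=(e^y,\zeta),\qquad H_4=(y,e^y\zeta),\qquad H_F=(e^\zeta-1,\ \zeta^2-y).$$
For these nine indices choose distinct $x_i\in\mathbb R^{d-2}$ and distinct $z_i\in\mathbb R$, of size at most $\delta$, with $x_P=0$ and $z_P=0$. On
$$R_i=\{|x|\le2,\ |y|\le10,\ |z-z_i|\le10\varepsilon\}$$
set
$$f_*(x,y,z_i+\varepsilon\zeta)=(x_i+\varepsilon^2O_ix,\ H_i(y,\zeta)).$$
Here $O_Q$ is a coordinate reflection and the other $O_i$ are the identity.

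These are orientation-preserving embeddings of disjoint boxes with disjoint images. By the disc theorem they extend to a compactly supported diffeomorphism of $\mathbb R^d$, which we place in a chart of $M$. Let $U$ be the $C^2$-neighbourhood of $f_*$ of size $\nu$.

Every $f\in U$ has saddle fixed points $P\in R_P$ and $Q\in R_Q$, of unstable dimensions $1$ and $2$. We take their local invariant manifolds as graphs over the appropriate coordinates in $\{|x|\le1,\ |y|,|z|\le9\}$.

Until §7, fix a finite $r\ge2$ and a smooth family in $U$. After a $C^r$-small perturbation, it is polynomial in $(a,x,y,z)$ near each $\Pi\times R_i$.

## 3. Pulling back discs

### The graph transforms

We pull back graphs $(y,z)=\sigma(x)$, which we call *discs*. Let $\mathcal D_b$ be the complex $b$-neighbourhood of $[-1,1]^{d-2}$, with $b$ small depending on the family. Let $\mathcal B$ be the real Banach space of holomorphic maps $\sigma:\mathcal D_b\to\mathbb C^2$, real at real points, with finite norm
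$$\|\sigma\|=\max(|\sigma(0)|,\ \sup\|D\sigma\|).$$
The *height* $y(\sigma)$ is the first coordinate of $\sigma(0)$. Write $\sigma=y(\sigma)\mathbf e+\sigma^\perp$, where $\mathbf e$ is the constant map $(1,0)$. Consider the open convex set
$$\Omega=\Big\{|y(\sigma)|<3,\ \ \|\sigma^\perp\|<\tfrac12,\ \ \sup_{\frac12\mathcal D_b}\|D^2\sigma\|<1\Big\}.$$

**Lemma 1.** *For $i\in\{+,-,Q,1,2\}$, pulling back by $f_a|R_i$ defines a smooth map $G_i:\Pi\times\Omega\to\mathcal B$ with bounded derivatives of every order. The map and each derivative, evaluated on bounded arguments, have relatively compact range. Moreover $(G_i\sigma)^\perp=O(\delta)$ in $C^2$, and*
$$y(G_i\sigma)=g_i(y(\sigma))+O(\delta),\qquad DG_i\,v=g_i'\,y(v)\,\mathbf e+O(\delta)\|v\|.\tag{1}$$

*Proof.* Write $f_a|R_i$ in cross form, $(x',y,z)=(X,Y,Z)(x,y',z')$, for $|x|\le\frac32$ and $|y'|,|z'|\le4$. This analytic map is $O(\delta)$-close in $C^2$ to $(0,g_i(y'),0)$. The same holds on a small complex neighbourhood.

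For $x\in\mathcal D_{2b}$, the map $x'\mapsto X(x,\sigma(x'))$ is a contraction of $\frac12\mathcal D_b$ into $\frac14\mathcal D_b$, because its values are $O(\delta)$ with imaginary parts $O(\delta b)$. Its fixed point $x'(x)$ is $O(\delta)$ in $C^2$. We have
$$G_i\sigma=(Y,Z)(x,\sigma(x')),\qquad DG_i\,v=\partial_{(y',z')}(Y,Z)\,\big(I-D\sigma(x')\,\partial_{(y',z')}X\big)^{-1}v(x').$$
These formulas give the estimates.

The construction also works for complex $(a,\sigma)$ within a uniform distance of $\Pi\times\Omega$. It gives a bounded holomorphic map into the bounded holomorphic functions on $\mathcal D_{2b}$. Cauchy's estimates and Montel's theorem give the remaining assertions. ∎

The map $G_Q$ contracts $\Omega$. Its fixed point $\sigma_Q(a)$ has graph $W^s_{\rm loc}(Q)$.

If $|y(\sigma)|\le1$, then $G_+$ or $G_-$, chosen by the sign of the height, sends $\sigma$ to a disc with $|y|\le0.8$. We call this a *greedy step*.

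### Markers

For $m\ge1$, the *marker* $[m]$ is the composition $G_{[m]}=G_1G_Q^mG_2$. The discs in its image lie in the compact set of pairs $(a,p)$ whose forward itinerary begins with $R_1$, then $m$ visits to $R_Q$, then $R_2$.

Slightly enlarging the $R_i$ gives pairwise disjoint neighbourhoods of these compact sets. Let $\chi_m(a,p)$ be a bump function supported in the $m$-th neighbourhood and equal to $1$ near the $m$-th compact set. For finitely many small smooth functions $t_m$, precompose $f_a$ with
$$p\mapsto p-\sum_m\chi_m(a,p)\,t_m(a)\,(0,1,0).$$
This replaces each $G_{[m]}$ by $G_{[m]}+t_m(a)\mathbf e$ and does not change $f_a|R_i$ for $i\ne1$. We call it *translating the markers*.

Let $\sigma_m(a)=G_{[m]}\sigma_Q(a)$, before translation. These discs have $|y|\le0.8$. Since $G_Q$ contracts, each $a$-derivative of $\sigma_m$ is bounded uniformly in $m$.

An *alphabet* consists of $+,-,Q$ and finitely many markers. A word $w$ defines a composition $G_w$, the first letter being applied first. The word is *admissible* at $\sigma$ if all successive heights lie in $(-1,1)$. Its *gain* is $\|DG_w(\sigma)\|$.

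### Linear estimates

Let $\mathcal C=\{v:\|v^\perp\|\le|y(v)|\}$. Let $(A_j)$ be operators satisfying the derivative estimate in (1), and put $A^{(n)}=A_{n-1}\cdots A_0$. Call the sequence *expanding* if, for some $c>0$ and $\lambda>1$,
$$\|A_{j+n-1}\cdots A_j\|\ge c\lambda^n\quad\text{for all }j,n.$$

**Lemma 2.** (a) *If $v\in\mathcal C$, then $A^{(n)}v\in\mathcal C$ and $\|A^{(n)}v\|\ge\frac12\|A^{(n)}\|\|v\|$.*

*Suppose that the sequence is expanding, and consider $v_{j+1}=A_jv_j+b_j$ with $\|b_j\|\le\bar b$. The following hold with $C=C(c,\lambda)$.*

(b) *$\|v_n-A^{(n)}v_0\|\le C\bar b\,\|A^{(n)}\|$.*

(c) *For each $v$ there is exactly one $\tau\in\mathbb R$ for which the solution with $v_0=v+\tau\mathbf e$ is bounded. It satisfies $|\tau|+\sup\|v_j\|\le C(\|v\|+\bar b)$ and $\limsup\|v_j\|\le C\bar b$. Every unbounded solution tends to infinity and eventually lies in $\mathcal C$.*

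(d) *Let $\ell$ be a linear form with $\ell(\mathbf e)=1$ and $\|\ell-y\|\le\frac1{10}$. On a finite time interval, the conditions $v_0=v+\tau\mathbf e$ and $\ell(v_n)=\beta$ determine a unique solution. It satisfies $|\tau|+\max\|v_j\|\le C(\|v\|+\bar b+|\beta|)$.*

*Proof.* By (1), each $A_j$ sends $\mathcal C$ into a cone $\|v^\perp\|\le O(\delta)|y(v)|$. Starting from $\ell_n=\ell$, put $\ell_j=\ell_{j+1}A_j/\ell_{j+1}(A_j\mathbf e)$. By (1), every $\ell_j$ satisfies the hypotheses on $\ell$.

Take $\ell=y$. For unit $v\in\mathcal C$, the ratio $\|A^{(n)}v\|/\|A^{(n)}\mathbf e\|=|\ell_0(v)|$ lies in $[0.9,1.1]$. Every unit vector is a convex combination of two unit vectors of $\mathcal C$. This proves (a).

By (a), $\|A_{n-1}\cdots A_j\|\le4\|A^{(n)}\|/\|A^{(j)}\|$. Summing gives (b).

If $v\in\ker\ell_j$, then $|y(v)|\le\|v\|/10$, so $\|A_jv\|\le\|v\|/2$. Hence $\ker\ell_j\oplus\mathbb RA^{(j)}\mathbf e$ is an invariant splitting into a contracted space and an expanded line, with uniformly bounded projections. On an infinite interval, use weak-$*$ limits of the $\ell_j$. Solving the first component forwards and the second backwards gives (c) and (d). ∎

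## 4. Parablenders of every order

List the monomials in $k$ variables of degree at most $r$ as $\pi_0=1,\pi_1,\dots,\pi_L$, by nondecreasing degree. The *$l$-jet* of a family of discs at a parameter is the list of its Taylor coefficients of indices $0,\dots,l$.

At each parameter the maps $G_i$ act on $l$-jets. Write an $l$-jet as $(\xi,v)$, where $\xi$ is an $(l-1)$-jet with underlying disc $\sigma$. By the chain rule, the action has the form
$$(\xi,v)\longmapsto\big(G_i\xi,\ DG_i(\sigma)v+b_i(a,\xi)\big).\tag{2}$$
Let $K^l_R$ be the open set of $l$-jets whose underlying disc lies in $\Omega\cap\{|y|<1\}$ and whose other coefficients have norm less than $R$. For a given alphabet and parameter, consider the following property.

> **C($l$).** There is $R$ such that every $l$-jet over $\Omega\cap\{|y|<1\}$ is sent into $K_R^l$ by admissible words of arbitrarily large gain.

The property persists when $R$ or the alphabet is enlarged. Greedy steps give C(0).

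**Lemma 3.** *Suppose C($l$) holds at $a_0$ with radius $R$. There are a neighbourhood $V$ of $a_0$, a finite set of words $\mathcal W$, and $\epsilon_0>0$ with the following property. For each $\xi\in K^l_R$ there is $w\in\mathcal W$ which, for all $a\in V$ and all $\xi'\in K_R^l$ within $\epsilon_0$ of $\xi$, is admissible, sends $\xi'$ into $K_R^l$, and has gain greater than $4$.*

*Proof.* By Lemma 1, greedy steps send $K^l_R$ into a compact set of jets over $\Omega\cap\{|y|<1\}$. At each point of this set, C($l$) gives a word of gain greater than $100$. That word also works for nearby jets and parameters. Take a finite subcover and a Lebesgue number, and prefix the words with the greedy step. ∎

A *$\mathcal W$-orbit* is an infinite admissible orbit made of blocks from $\mathcal W$, each ending in $K_R^l$ and having gain greater than $4$. For $a\in V$, every point of $K^l_R$ has one. These orbits are uniformly bounded. They are uniformly expanding, since each block at least doubles the vectors of $\mathcal C$.

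To raise the order we need only a weak nondegeneracy condition.

> **N($l$).** There is an infinite word, admissible and expanding at $\sigma_Q$, along which the orbit of the $(l-1)$-jet of $\sigma_Q$ is bounded and the orbit of its $l$-jet is unbounded.

**Lemma 4.** *At any parameter, C($l-1$) and N($l$) imply C($l$).*

*Proof.* The idea is to let the last coefficient grow, and then use $G_Q$ to shrink it to approximately the value that has a bounded orbit.

Let $(\xi_Q,v_Q)$ be the $l$-jet of $\sigma_Q$. By Lemma 2(c), there is $\tau$ such that $(\xi_Q,v_Q+\tau\mathbf e)$ has a bounded orbit along the word in N($l$). By N($l$), $\tau\neq0$.

Choose a radius $R$ for C($l-1$) so large that this orbit lies in $K^l_R$. Take $\mathcal W$ from Lemma 3 at level $l-1$. By Lemma 2 there is $C_1$ such that the last coefficient over any $\mathcal W$-orbit satisfies
$$\|v_n\|\le(\|v_0\|+C_1)\|A^{(n)}\|,\tag{3}$$
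and satisfies $\limsup\|v_n\|\le C_1$ if it is bounded.

Let $W$ be an initial segment of the word in N($l$), with gain $S$ so large that $S|\tau|/1000>\max(R,C_1)$. Put
$$R'=S|\tau|/500,\qquad K'=K_R^{l-1}\times\{\|v\|<R'\}.$$

*Claim. Every $(\xi,v)$ with $\xi\in K_R^{l-1}$ is sent into $K'$ by an admissible word. If $\|v\|<R'$, the word can be chosen with gain greater than $4$.*

Follow a $\mathcal W$-orbit of $\xi$, and consider the jets $(\xi_n,v_n)$ at the ends of blocks. If $v_n$ is bounded, any sufficiently long initial segment works.

Otherwise $\|v_n\|\to\infty$ and eventually $v_n\in\mathcal C$. Apply $G_Q^j$, and let $B_j$ be its derivative at the underlying disc. By (2), the resulting jet is
$$G_Q^j(\xi_n,0)+(0,B_jv_n).$$
As $j\to\infty$, the first term tends to $(\xi_Q,v_Q)$ uniformly in $n$. This follows from the contraction of $G_Q$, by induction on the coefficients.

Each step multiplies $y(B_jv_n)$ by $-\gamma+O(\delta)$. So its sign alternates, while its modulus decreases by about one part in $10^4$. Hence we can choose $j=j(n)\to\infty$ with
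$$\|B_jv_n-\tau\mathbf e\|\le|\tau|/1000 .$$
Now apply $W$. For large $n$ it is admissible, the resulting $(l-1)$-jet lies in $K_R^{l-1}$, and the last coefficient has norm at most $R+S|\tau|/1000+o(1)<R'$.

If $\|v\|<R'$, then (3) gives
$$\|B_j\|\,\|A^{(n)}\|\ge\frac{0.999|\tau|}{2R'}>\frac{249}S .$$
By Lemma 2(a), the whole word has gain at least $249/8-o(1)>4$. This proves the claim.

By C($l-1$) and the claim, every jet over $\Omega\cap\{|y|<1\}$ can be sent into $K'\subset K^l_{R'}$. Repeating the claim makes the gain arbitrarily large. ∎

**Lemma 5.** *Suppose C($l-1$) holds at every parameter for some alphabet. After adding finitely many markers and translating them by arbitrarily small polynomials, N($l$) holds at every parameter.*

*Proof.* Let $\mathcal P$ be a small ball about $0$ in the space of polynomials of degree at most $r$. Cover $\Pi$ by finitely many sets $V$ from Lemma 3. Take the radii large enough that $K^{l-1}_R$ contains all jets of all the families $\sigma_m+t\mathbf e$, $t\in\mathcal P$. Translating new markers does not affect the words in $\mathcal W$. We may therefore treat each $V$ separately, using different markers.

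Call $(a,t)\in V\times\mathcal P$ *bad for $m$* if the $l$-jet of $\sigma_m+t\mathbf e$ at $a$ stays bounded over every $\mathcal W$-orbit of its $(l-1)$-jet. By Lemma 2(c), the bound is then uniform. If $(a,t)$ is not bad, translating $[m]$ by $t$ gives N($l$) at $a$.

Suppose that $(a,t)$ and $(a',t')$ are bad for $m$. Suppose also that $|a-a'|=O(\eta)$ and that the $(l-1)$-jets of $t$ at $a$ and of $t'$ at $a'$ differ by $O(\eta)$. Let $\vartheta$ be the difference of their $l$-th coefficients. We claim that
$$|\vartheta|=O(\eta^\beta),\tag{4}$$
with $\beta>0$ independent of $m$.

The blocks have a common Lipschitz constant. By Lemma 3, we can therefore choose $\mathcal W$-orbits of the two $(l-1)$-jets that share their first $N=\lfloor c\log(1/\eta)\rfloor$ blocks and stay $O(\eta^{1/2})$-close during these blocks. Here $c>0$ does not depend on $m$.

During this time, the difference of the last coefficients satisfies
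$$\Delta_{j+1}=A_j\Delta_j+O(\eta^{1/2}),\qquad \Delta_0=\vartheta\mathbf e+O(\eta),\qquad\Delta_j=O(1).$$
Lemma 2(a),(b) gives $|\vartheta|=O(2^{-N}+\eta^{1/2})$, which is (4).

Fix a parameter ball of radius $\eta$, and use the Taylor coefficients at its centre as coordinates on $\mathcal P$. This change of coordinates preserves volume. Let $E_m$ be the set of $t$ such that $(a,t)$ is bad for $m$ for some $a\in V$ in this ball. By (4), the $\eta$-neighbourhood of $E_m$ meets every line parallel to the $l$-th axis in a set of diameter $O(\eta^\beta)$. So it has measure $O(\eta^\beta)$.

Take $J>k/\beta$ new markers, and cover $V$ by $O(\eta^{-k})$ balls. The tuples $(t_1,\dots,t_J)$ for which some $a\in V$ is bad for all $J$ markers have outer measure $O(\eta^{\beta J-k})$. Letting $\eta\to0$ shows that they form a null set. Choose an arbitrarily small tuple outside it. ∎

Induction on $l$ now gives:

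**Proposition 6.** *After arbitrarily small translations of finitely many markers, there is an alphabet for which C($L$) holds at every parameter.*

Fix this alphabet. The markers outside it will be called *private*.

## 5. Persistent heterodimensional cycles

A *connection over $V$* is an orbit segment from $W^u_{\rm loc}(P)$ to $W^s_{\rm loc}(Q)$, smooth in $a\in V$, of the following kind. Its first point is the intersection of $W^u_{\rm loc}(P)$ with the disc $G_wG_{[m]}\sigma_Q$, where $[m]$ is private and $w$ is a word in the fixed alphabet. It passes exactly once through the support of $\chi_m$, and avoids the supports of all other private markers.

**Proposition 7.** *Given $N_1$, there is an arbitrarily $C^r$-small perturbation after which $\Pi$ is covered by the relative interiors of finitely many closed boxes, each carrying $N_1$ connections with distinct private markers.*

*Proof.* Write $W^u_{\rm loc}(P)$ as $(x,y)=(\Gamma^x_a(z),\Gamma^y_a(z))$. For $\sigma\in\Omega$, solve $z=\sigma^z(\Gamma_a^x(z))$ and put
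$$\Lambda(a,\sigma)=\sigma^y(\Gamma_a^x(z))-\Gamma_a^y(z).$$
The disc meets $W^u_{\rm loc}(P)$ exactly when $\Lambda=0$. The function $\Lambda$ has bounded derivatives of all orders, and $\Lambda(a,\cdot)$ is $O(\delta)$-close to the height in $C^1$.

Fix a private marker $[m]$ and $c\in\Pi$. Take a $\mathcal W$-orbit of the $L$-jet of $\sigma_m$ at $c$, with underlying discs $\sigma^j$. A finite cover by neighbourhoods from Lemma 3 makes all constants below independent of $c$.

Stop the orbit at the end of a block, at time $n$, and append $n_0$ greedy steps. Each of them expands $\mathcal C$ by at least $4/3$. By the intermediate value theorem, adding $s\mathbf e$ to $\sigma^n$, for some $|s|\le(3/4)^{n_0}$, makes the last disc satisfy $\Lambda=0$. This gives a pseudo-orbit with one small jump, whose derivatives are expanding uniformly in $n$ and $n_0$.

We seek a true orbit with the same letters at parameter $a$, starting at $\sigma_m(a)+t\mathbf e$ and ending in $\{\Lambda=0\}$. The unknowns are $t$ and the successive discs, with the supremum norm. By Lemma 2(d), the linearized system has a uniformly bounded inverse. By Lemma 1, all higher derivatives are uniformly bounded.

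Fix $n_0$ large. The implicit function theorem gives a solution $t_n(a)$ on a neighbourhood of $c$ of fixed size. Its orbit is uniformly close to the pseudo-orbit. All $a$-derivatives of $t_n$ and of the orbit are bounded independently of $n$.

Let $t_\infty$ be a $C^\infty$ limit of a subsequence of $(t_n)$. At $a=c$, the orbit of $\sigma_m+t_\infty\mathbf e$ stays close to $(\sigma^j)$ forever. Expansion in $\mathcal C$ forces $t_\infty(c)=0$. Moreover, the $L$-jets of both $\sigma_m$ and $\sigma_m+t_\infty\mathbf e$ have bounded orbits. Uniqueness in Lemma 2(c), applied to one coefficient at a time, shows that $t_\infty$ vanishes to order $r$ at $c$.

Consequently, for each small $\eta$, some $t=t_n$ satisfies
$$|\partial_a^\alpha t(a)|\le C\eta^{r+1-|\alpha|}\qquad(|a-c|\le\eta,\ |\alpha|\le r).\tag{5}$$

Fix $2^kN_1$ private markers, $N_1$ for each class in $(\mathbb Z/2)^k$. Then take $\eta$ small, with $1/\eta\in\mathbb N$. For each $c\in\Pi\cap\eta\mathbb Z^k$, translate the markers of the class of $c/\eta$ by their functions $t$, multiplied by a cut-off. Take the cut-off equal to $1$ on $|a-c|\le0.6\eta$ and supported in $|a-c|<\eta$.

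Cut-offs of the same class have disjoint supports. By (5), the perturbation is $O(\eta)$ in $C^r$. The boxes $\Pi\cap\{|a-c|\le0.6\eta\}$ carry the required connections. ∎

## 6. Proof of Theorem B

We use the connections to build periodic orbits whose rescaled return maps are close to compositions of Hénon maps. We then make the two-dimensional return jet exactly the identity. In this section, jets are ordinary jets in the phase variables.

### 6.1. Products of Hénon maps

Let $\mathcal S$ be the connected Lie group of area-preserving $r$-jets of maps $(\mathbb R^2,0)\to(\mathbb R^2,0)$. Its Lie algebra consists of the polynomial Hamiltonians with terms of degrees $2,\dots,r+1$. Put
$$h_i(y,z)=(z,\ -\beta_iy+\alpha_iz+\kappa_iz^2).$$

**Lemma 8.** *There are $T$ and coefficients with $\beta_i=1$, $\kappa_i\ne0$ and $\kappa_T>0$ such that $h_T\circ\dots\circ h_1=-\mathrm{id}$ in $\mathcal S$. They can be chosen so that the product, as a function of $(\alpha_i,\kappa_i)_i$, is a submersion into $\mathcal S$ there.*

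*Proof.* At first allow $\kappa_i=0$. The products include the quarter-turn $J(y,z)=(z,-y)$ and the shears $J^3h_i=(y-\alpha_iz-\kappa_iz^2,z)$. They therefore form a group containing the flows of the Hamiltonians $y^2,z^2,z^3$.

These Hamiltonians generate the Lie algebra. Indeed, the first two generate $\mathfrak{sl}_2$, which acts irreducibly in each degree, and $\{z^3,y^m\}$ is nonzero of degree $m+1$. So the group is $\mathcal S$, and a suitable product of conjugates of these flows is a submersion in the flow times near $0$.

Choose these times nonzero. Append fixed factors, ending with $J^4$, so that the product is $-\mathrm{id}$. Finally, replace every fixed coefficient $\kappa_i=0$ by a small positive number, and readjust the times by the implicit function theorem. ∎

Repeat this list twice. Let $\omega$ denote the vector of all coefficients of $h_1,\dots,h_{2T}$. It will vary in a small fixed box about the value $\omega_*$ just constructed.

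### 6.2. Periodic orbits

Let $n$ be large. A smooth quantity depending on $n$ is *tame* if it and each of its derivatives are $O(n^C)$. It is *negligible* if it and each of its derivatives are $O(e^{-cn})$. The positive constants may depend on the order. By interpolation, a tame and exponentially small quantity is negligible, also on boxes with sides of polynomially small length.

A *run* is a sequence of consecutive iterates in $R_P$, or in $R_Q$, of length comparable to $n$. Our periodic itinerary has $2T$ passages through $R_F$, called *folds* and indexed cyclically. Fold $i$ is joined to fold $i+1$ by *leg $i$*. A leg consists of $2K+1$ pieces of the form
$$P\text{-run},\quad\text{connection},\quad Q\text{-run},$$
separated by $K$ passages through $R_3$ and $K$ passages through $R_4$. The integer $K$ depends only on $f_*$ and is chosen in §6.3.

All connections are taken over one box of Proposition 7, with distinct private markers. We allow an additional translation $\tau$ of each of these markers.

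We prescribe three *controls* for each $i$:

* the value $s_i\in[-1,1]$ of $\zeta$ at fold $i$;
* the common value $s_i'\in[-2,2]$ of $y$ at the passages through $R_3$ in leg $i$;
* the common value $s_i''\in[-2,2]$ of $y$ at the passages through $R_4$ in leg $i$.

**Existence.** A $P$-run is determined by its initial $(x,y)$ and final $z$. A $Q$-run is determined by its initial $x$ and final $(y,z)$. In both cases the orbit equations, in cross form, are a uniform contraction in the supremum norm. All derivatives of the solution are therefore bounded independently of the length. The initial and final points are exponentially close to the local stable and unstable manifolds, so these errors are negligible.

If the errors are dropped, the equations for joining the runs decouple into two kinds.

* At a passage through $R_3$, $R_4$ or $R_F$, we seek a point of $W^u_{\rm loc}(Q)\cap f^{-1}W^s_{\rm loc}(P)$ with the prescribed control. This system is nondegenerate for $f_*$, hence throughout $U$.
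* At a connection, we seek its first point and $\tau$. This reduces to $\Lambda=0$, which holds at $\tau=0$. The $\tau$-derivative is $D\Lambda\,DG_w\mathbf e\neq0$, by Lemma 2(a).

The implicit function theorem thus gives a periodic orbit for all parameters in the box and all controls. The translations $\tau$ are negligible. Around each passage or connection, the orbit differs negligibly from a heteroclinic orbit between $P$ and $Q$ that does not depend on $n$. This holds up to three quarters of the way along the adjacent runs. We call these heteroclinic orbits the *limit orbits*.

**Frames.** Away from the folds, $Df$ along the orbit is $O(\nu)$-close to a matrix $\mathrm{diag}(\varepsilon^2O_i,\lambda_y,\lambda_z)$ with
$$\varepsilon/2\le|\lambda_y|\le e^2,\qquad\lambda_z\ge e^{-2}/\varepsilon .\tag{6}$$
At a fold, the $(y,z)$-block has an inverse of norm $O(1)$. The graph transform therefore gives an invariant splitting $E^x\oplus E^{yz}$ along the whole orbit.

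On each leg, split $E^{yz}=E^y\oplus E^z$ as follows. Push forward the line $dy=0$ from the start of the leg to obtain $E^z$. Pull back the line $dz=0$ from its end to obtain $E^y$. Identify $E^x,E^y,E^z$ with the coordinate spaces by projection.

This gives affine *frame coordinates* at each orbit point. Let $f_j$ be the $j$-th step in these coordinates. Its linear part is block diagonal. The $(y,z)$-block is diagonal on legs, and at a fold we write it as
$$\begin{pmatrix}t_{yy}&t_{yz}\\ t_{zy}&t_{zz}\end{pmatrix}.$$

The frames solve uniformly contracting recursions. Their derivatives are therefore uniformly bounded. Up to the middle of each run, they differ negligibly from the analogous frames on the limit orbits. The latter converge exponentially to the eigenframes at $P$ and $Q$.

On a limit orbit with control $s$, the $s$-derivatives of the points decay exponentially in both time directions, uniformly on $U$. Also $D^2f=O(\nu)$ on $R_P\cup R_Q$. Differentiating the recursions shows that the $s$-derivatives of the frames are $O(\nu)$ and decay exponentially. In particular, on the limit orbit through a fold,
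$$(t_{yz},t_{zy},t_{zz})=(e^s/\varepsilon,\ -1,\ 2s/\varepsilon)+O(\nu)\quad\text{in }C^1(s).\tag{7}$$
So $t_{zz}$ has a unique zero $s_*(a)=O(\nu)$, and this zero is simple.

Let $\mu_i$ and $\Sigma_i>0$ be the products of the $y$- and $z$-multipliers along leg $i$. Let $n_P,n_Q$ be the total lengths of its runs. Summing logarithms gives
$$(\log|\mu_i|,\log\Sigma_i)=n_P\ell_P(a)+n_Q\ell_Q(a)+K\Theta(a,s_i',s_i'')+\Theta_i(a,s_i,s_{i+1})+\text{negligible}.\tag{8}$$
Here $\ell_P,\ell_Q$ are the corresponding logarithms at the fixed points. The smooth functions $\Theta,\Theta_i$ do not depend on the run lengths, and $\Theta=(s',s'')+O(\nu)$ in $C^1(s',s'')$.

**Two nonzero coefficients.** Take the limit orbit through a fold with $s=s_*(a)$, and let $f_0$ be the fold step. For $j\ge1$, let $m_j^y,m_j^z$ be the multipliers from time $1$ to time $j$. For $j\le0$, let them be the multipliers from time $0$ back to time $j$. Write $[\,\cdot\,]$ for a Taylor coefficient, and put $\varphi_j=\log|\det\partial_{(y,z)}(f_j^y,f_j^z)|$. Define
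$$q(a)=[z^2]f_0^z+t_{yz}^2\sum_{j\ge1}[y^2]f_j^z\,\frac{(m_j^y)^2}{m^z_{j+1}}+t_{zy}\sum_{j<0}[z^2]f_j^y\,\frac{(m_j^z)^2}{m^y_{j+1}},$$
$$q'(a)=\sum_{j\le0}\partial_z\varphi_j(0)\,m_j^z+t_{yz}\sum_{j\ge1}\partial_y\varphi_j(0)\,m_j^y .$$
These series converge geometrically. Since $f_*$ is affine on $R_P$ and $R_Q$,
$$q=\varepsilon^{-2}+O(\nu)>0,\qquad q'=\varepsilon^{-1}+O(\nu)>0 .$$

### 6.3. Choosing the lengths and the controls

Now restrict $a$ to a box $\Pi\cap\{|a-c|\le n^{-2}\}$. Put
$$\rho_1=\rho_{T+1}=e^{-n},\qquad|\rho_i|=e^{-(1+\theta)n}\ \text{ for the other } i,\qquad\operatorname{sgn}\rho_{i+1}=\operatorname{sgn}\kappa_i ,$$
where $\theta>0$ is small. We choose the controls, as functions of $(a,\omega)$, so that
$$t_{zz}^{(i)}=\frac{q\alpha_i\rho_i}{\kappa_i},\qquad\Sigma_i=\frac{\kappa_i\rho_{i+1}}{q\rho_i^2},\qquad\mu_i=-\frac{q\beta_{i+1}\rho_{i+1}^2}{\kappa_{i+1}\,t_{zy}^{(i+1)}\,t_{yz}^{(i)}\,\rho_i}.\tag{9}$$
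Superscripts indicate the fold.

To see that this is possible, note that the required value of (8) is $n((-1,1)+O(\theta))+O(1)$. Up to $O(\nu)$,
$$\ell_P=(\log(\varepsilon/2),\,-\log\varepsilon),\qquad\ell_Q=(-\log\gamma,\,-\log\varepsilon).$$
The vector $(-1,1)$ is a positive combination of these two, with the larger coefficient on $\ell_P$. The same holds for the required vector if $\theta$ is small and $n$ is large.

The sign of $\mu_i$ is set by the parity of $n_Q$. Choose $K$ to exceed by at least $2$ the diameter of a fundamental parallelogram of $\mathbb Z\ell_P+2\mathbb Z\ell_Q$ for $f_*$. We can then choose $n_P>n_Q$, both comparable to $n$ and with the correct parity, so that (8) misses its required value by less than $K$ at the controls $(s_*,0,0)$. This holds on the whole box, because the variation in $a$ is $O(1/n)$ and the $\omega$-box is small. Distribute these lengths as evenly as possible among the runs.

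Up to negligible terms, the first equation in (9) says $s_i=s_*(a)$. By (8), the other two then have a unique solution $(s_i',s_i'')\in[-\frac32,\frac32]^2$. The Jacobian of this triangular system has a uniformly bounded inverse. Hence (9) has a tame solution, and $s_i-s_*(a)$ is negligible.

### 6.4. Rescaling

At the start of leg $i$ define signed scales
$$Y=t_{yz}^{(i)}\rho_i,\qquad Z=q\rho_i^2/\kappa_i .$$
Transport them along the leg by the $y$- and $z$-multipliers, obtaining $Y_j,Z_j$ at every orbit point. By (9), on arrival at fold $i$,
$$Y=-\frac{q\beta_i\rho_i^2}{\kappa_it_{zy}^{(i)}},\qquad Z=\rho_i .$$
Put $D_j=(Y_j^2+Z_j^2)^{1/2}$. Rescale the frame coordinates $x,y,z$ by $D_j^{3/2},Y_j,Z_j$ respectively. The logarithms of the moduli of these scales are tame.

We need two facts about their sizes.

**(S1)** The ratio $Y_j^2/|Z_j|$ is bounded at the start of a leg and, by (6), at least halves at each step. The ratio $Z_j^2/|Y_j|$ is bounded at the end and at least halves at each backward step. In particular $\min(|Y_j|,|Z_j|)\ge cD_j^2$.

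**(S2)** We have $D_j=O(e^{-n})$. Moreover $e^nY_j$ is negligible outside the runs immediately after folds $1$ and $T+1$, and $e^nZ_j$ is negligible outside the runs immediately before them. Indeed, $|Z_j|$ increases geometrically along each leg, and each $P$-run contracts $y$ exponentially more than the following $Q$-run expands it.

Consider a rescaled step. Its linear $x$-block has norm at most $2\varepsilon^2(3/\varepsilon)^{3/2}<\frac12$. By (S1), the following terms have coefficients $O(D_j^{1/2})$, and so are negligible:

* all nonlinear terms in the $x$-component;
* all nonlinear terms containing $x$;
* all terms of degree at least three.

On a leg, the linear $(y,z)$-block is the identity. The only remaining quadratic terms that can fail to be negligible are $y^2$ in the $z$-component and $z^2$ in the $y$-component. By (S1), these give geometrically decaying shears just after and just before the folds, respectively.

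At fold $i$, the planar part of the rescaled step is, up to negligible terms,
$$\Big(z,\ -\beta_iy+\alpha_iz+\frac{\kappa_i}q\,[z^2]f_0^z\;z^2\Big).$$
Composing with the adjacent shears adds $\kappa_i/q$ times the two series in the definition of $q$ to the coefficient of $z^2$. The result is $h_i$.

Start the return map at a passage through $R_3$ in leg $2T$, and write $u=(y,z)$. There are $O(n)$ steps, and all partial compositions have bounded jets. The $r$-jet of the rescaled return map is therefore
$$(x,u)\mapsto\big(0,\ h_{2T}\circ\dots\circ h_1(u)\big)+\text{negligible}.$$

Its linear $x$-block is negligible, and its linear $u$-block is uniformly invertible. Solving the invariance equation degree by degree gives a unique graph $x=\psi(u)=O(|u|^2)$, invariant to order $r$, with negligible coefficients. The induced $r$-jet on this graph is
$$G=h_{2T}\circ\dots\circ h_1+\text{negligible}.\tag{10}$$

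### 6.5. The Jacobian

Hénon maps have constant Jacobian, so (10) alone does not allow us to solve $G=\mathrm{id}$. Put $\mathcal J=\log\det DG$, an $(r-1)$-jet. We claim that
$$e^n\big(\mathcal J-\mathcal J(0)\big)=q'(a)\,\big(z+z\circ h_T\circ\dots\circ h_1\big)+\text{negligible}.\tag{11}$$

Let $p_j(u)$ be the $j$-th iterate of the point of the graph over $u$, written in unscaled frame coordinates. As a jet,
$$p_j=\big(O(D_j^{3/2}),\ Y_j\,y_j(u),\ Z_j\,z_j(u)\big),$$
where $y_j,z_j$ are bounded and tame. Let $L_j(u)$ be the slope of the tangent plane of this parametrized surface over the $(y,z)$-plane. Then $L_j(0)=0$, and
$$L_{j+1}=(\partial_xf_j^x\,L_j+\partial_uf_j^x)\,(\partial_xf_j^u\,L_j+\partial_uf_j^u)^{-1},\qquad L_N=L_0\circ G .$$
Here $N$ is the period, and the derivatives are evaluated at $p_j(u)$.

At $p_j=0$, this recursion fixes $L=0$ and its derivative there has norm at most $\frac12$. The jets $p_j$ are negligible. Suppose the terms of all the $L_j$ of degree below $m$ are negligible. Their terms of degree $m$ then satisfy a linear recursion with contraction $\frac12$ and negligible forcing. Since $DG(0)$ is uniformly invertible, the closing condition makes these terms negligible too. By induction, every $L_j$ is negligible.

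The chain rule gives
$$\mathcal J=\sum_j\log\big|\det(\partial_uf_j^u+\partial_xf_j^u\,L_j)\big|.$$
Since $\partial_xf_j^u(0)=0$, the $j$-th summand minus its value at $u=0$ is
$$\partial_y\varphi_j(0)\,Y_jy_j+\partial_z\varphi_j(0)\,Z_jz_j+D_j\cdot(\text{negligible}).$$
Multiply by $e^n$. By (S2), only the $z$-terms up to folds $1$ and $T+1$, and the $y$-terms after them, survive. Near either fold, these jets $z_j$ and $y_j$ all equal the rescaled $z$-coordinate at the fold, up to negligible terms. Their coefficients sum to $q'(a)$, again up to negligible terms. This proves (11).

### 6.6. Making the jet the identity

Let $\mathrm{pr}$ be a smooth local retraction of the space of planar $r$-jets fixing $0$ onto $\mathcal S$, near the identity. Consider the equations in $\omega$
$$\mathrm{pr}(G)=\mathrm{id},\qquad\mathcal J(0)=0,\qquad\frac{e^n}{q'(a)}\big(\mathcal J-\mathcal J(0)\big)=0 .\tag{12}$$
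The last two say that $G\in\mathcal S$. So together they give $G=\mathrm{id}$.

By (10) and (11), this system differs negligibly from
$$\mathrm{pr}(h_{2T}\circ\dots\circ h_1)=\mathrm{id},\qquad\sum_i\log\beta_i=0,\qquad z+z\circ h_T\circ\dots\circ h_1=0 .$$
The latter system is independent of $a$ and $n$, and $\omega_*$ solves it. It is a submersion at $\omega_*$, for the following reasons.

* The coefficients $\alpha_i,\kappa_i$ with $i\le T$ control the third equation. This follows from Lemma 8, because every polynomial of degree less than $r$ vanishing at $0$ is the $z$-component of a Hamiltonian field vanishing at $0$.
* The coefficient $\beta_{2T}$ controls the second equation without affecting the third.
* The coefficients $\alpha_i,\kappa_i$ with $i>T$ control the first equation without affecting the other two.

Restrict $\omega$ to a fixed affine subspace through $\omega_*$ on which the derivative is invertible. The implicit function theorem solves (12) with $\omega(a)-\omega_*$ negligible. The corresponding controls are tame, so the marker translations $\tau(a)$ are negligible.

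### 6.7. All parameters at once

Each periodic orbit uses $N_2=2T(2K+1)$ connections. Apply Proposition 7 with $N_1=3^kN_2$, and then take $n$ large.

For $c\in\Pi\cap n^{-2}\mathbb Z^k$, the set $\Pi\cap\{|a-c|<n^{-2}\}$ lies in a box of Proposition 7 and meets at most $3^k-1$ other such sets. We can therefore assign $N_2$ connections to each set, one set at a time, so that overlapping sets use different private markers. Only finitely many choices of connections occur, so the estimates above are uniform.

Perform the translations $\tau(a)$, with cut-offs supported in these sets and equal to $1$ on $|a-c|\le0.8n^{-2}$. The cut-offs cost a factor $O(n^{2r})$, so the total perturbation tends to $0$ in $C^r$.

Each orbit passes exactly once through each of its own private markers, and avoids all other private markers. Its minimal period is therefore its full length, which exceeds $N_0$. Orbits belonging to overlapping sets are distinct.

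Fix $n$. Near each periodic point, the change $x\mapsto x-\psi(u)$ makes the return map fix $\{x=0\}$ pointwise to order $r$. Its linear part is $(S_ax,u)$, with $\|S_a\|<\frac14$.

The operator $\phi\mapsto\phi(S_ax,u)-\phi(x,u)$ is invertible on homogeneous polynomials that vanish at $x=0$. Successive changes $u\mapsto u+\phi_a(x,u)$ therefore bring the return map to the form
$$(g_a(x,u),u)+O(|(x,u)|^{r+1}),\qquad g_a(0,u)=0 .$$
All these changes are smooth in $a$.

Remove the remainder with a cut-off in a ball of radius $\eta$ about the periodic point, and a fixed parameter cut-off equal to $1$ on $|a-c|\le0.6n^{-2}$. The $a$-derivatives of the remainder vanish to the same order, so this perturbation is $O(\eta)$ in $C^r$. For small $\eta$, the modifications for different orbits have disjoint supports. Shrinking the charts gives Theorem B. ∎

## 7. Proof of Theorem A

For $N\ge1$, consider three conditions on a diffeomorphism $f$:

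1. $f$ has a hyperbolic sink of period at least $N$;
2. for some $n\ge N$, the map $f^n$ has at least $Nb_n$ hyperbolic fixed points;
3. for some $\epsilon<1/N$, all $g$ in a $C^1$-neighbourhood of $f$ satisfy $\mathscr E_g(\epsilon)\ge\exp(\epsilon^{-1+1/N})$.

Each condition is open. Since $\Pi$ is compact, the families satisfying it at every parameter form an open set. By Baire's theorem, it suffices to prove that each of these sets is dense.

Smooth families are dense, and Theorem B holds for every finite order. So, also when $r=\infty$, we may start with a family as in Theorem B, with $N_0=N$.

In each chart choose a compactly supported vector field on the $u$-disc, with flow $\phi^t$. A perturbation tending to $0$ in $C^\infty$ as $t\to0$ changes the return map to
$$(x,u)\mapsto(g_a(x,u),\phi^t(u))$$
for $|x|\le r_0$, where $r_0>0$ is fixed. Using parameter cut-offs, we arrange this over compact subsets of the boxes that still cover $\Pi$. The vector fields are arbitrary, since $t$ is chosen after them.

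For condition 1, take a field with a hyperbolic sink. For condition 2, take a field with at least $Nb_n$ hyperbolic zeros, where $n$ is the period of the disc.

For condition 3, let $m$ be large. By the Gilbert–Varshamov bound, there are $J\ge e^{c_0m}$ words $w\in\{0,1\}^m$ at mutual Hamming distance at least $m/4$, with $c_0>0$ absolute. The measures
$$\frac1m\sum_{j=1}^m\delta_{(j+w_j/2)/m}$$
on $\mathbb R/\mathbb Z$ are at mutual $W_1$-distance at least $1/(8m)$. Approximate them by smooth positive densities at mutual distance at least $1/(10m)$.

Fix an annulus in the $u$-disc, and divide it into $J$ concentric annuli of equal width. Let $B_i$ be the closed middle half of the $i$-th one. Choose the field to point into $B_i$ and to attract all of $B_i$ to its core circle. On that circle, let the flow have period $1$ and preserve the $i$-th density. Take $t$ small and irrational.

The return map sends $\widehat B_i=\{|x|\le r_0\}\times B_i$ into its interior and has a unique invariant probability measure there. Let $\nu_i$ be the corresponding $f_a$-invariant probability measure. For some $c>0$ independent of $m$, $t$ and $a$,
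$$\operatorname{vol}\widehat B_i\ge c/J,\qquad W_1(\nu_i,\nu_{i'})\ge c/m\quad(i\ne i').$$
The second inequality follows by testing against Lipschitz functions of the angle, multiplied by a fixed cut-off in the chart.

Let $g$ be sufficiently close to $f_a$. Each $\widehat B_i$ is still a trapping region for its return map. By upper semicontinuity of the set of invariant measures, all accumulation points of the empirical measures of points of $\widehat B_i$ lie within $c/(4m)$ of $\nu_i$.

Given fewer than $J/2$ probability measures, at least $J/2$ of the $\nu_i$ are at distance at least $c/(2m)$ from all of them. By Fatou's lemma, the upper limit in the definition of emergence is then at least
$$\frac J2\cdot\frac cJ\cdot\frac c{4m}=\frac{c^2}{8m}.$$
Thus $\mathscr E_g(c^2/(8m))\ge\frac12e^{c_0m}$. For large $m$ this gives condition 3, and completes the proof of Theorem A. ∎

**Remark.** Theorem A does not conflict with the stretched exponential upper bound of Kaloshin and Hunt [14]. Their result concerns a different notion of typicality, prevalence in the sense of Hunt, Sauer and Yorke.
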